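\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Noncollapsed almost Ricci-flat manifolds\\ with large second Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Question}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Os}{O^{\sharp}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\maketitle

\begin{abstract}
Cheeger and Naber asked whether a two-sided Ricci bound, a diameter bound and a lower volume bound control the second Betti number of a closed manifold. We show that in every dimension $n\geq 6$ they do not, even when the Ricci curvature tends to zero. The examples desingularise a Ricci-flat orbifold by a family of ALE spaces, in which arbitrarily many fibres degenerate. Each degenerate fibre is modelled on a quotient of a non-flat Calabi-Yau metric on $\C^3$. The family cannot be holomorphic, and the main work is to cancel the resulting Ricci curvature by solving linear equations along the fibres.
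\end{abstract}

\section{Motivations}

This paper comes from asking how much topology can hide near the singular set of a noncollapsed limit space with bounded Ricci curvature. Consider the closed Riemannian $n$-manifolds with
\begin{equation}\label{class}
|\Ric|\leq n-1,\qquad \diam\leq D,\qquad \Vol\geq v>0.
\end{equation}
Anderson and Cheeger \cite{AC} proved that there are finitely many diffeomorphism types if the curvature is also bounded in $L^{n/2}$, and Cheeger and Naber \cite{CN} removed this extra hypothesis for $n=4$. In the final section of \cite{CN} they report examples of Hein and Naber with $n\geq6$ and unbounded third Betti number, and they ask whether (\ref{class}) nevertheless implies $b_2\leq C(n,v,D)$. With only a lower Ricci bound this is false, by a construction of Perelman \cite{Perelman}.

We answer the question in the negative.

\begin{thm}\label{main}
For every $n\geq 6$ there are $v,D>0$ and closed Riemannian $n$-manifolds $M_k$, $k\geq1$, such that
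\[
\sup_{M_k}|\Ric|\to 0,\qquad \diam M_k\leq D,\qquad \Vol M_k\geq v,\qquad b_2(M_k)\geq 4k^2.
\]
They converge in the Gromov-Hausdorff sense to the product of a compact Ricci-flat $4$-orbifold and a flat torus.
\end{thm}

\begin{rmk}
Under (\ref{class}) there are also simply connected examples (Corollary \ref{simply}). Our metrics are not Einstein, and we do not settle the question for Einstein metrics or for $n=5$.
\end{rmk}

Here is an outline of the construction. The function $f=z_1z_2-z_3^3$ on $\C^3$ is invariant under
\[
\tau(z_1,z_2,z_3)=(\varpi z_1,\varpi^{-1}z_2,\varpi z_3),\qquad \varpi=e^{2\pi i/3}.
\]
The quotient of the central fibre is a flat cone $\C^2/\Gamma$ with $|\Gamma|=9$, and the quotients of the other fibres are smooth Ricci-flat ALE spaces. Given a surface $\Sigma$ and a function $b:\Sigma\to\C$, we replace $\C^2/\Gamma\times\Sigma$ by $\{f(p)=\eps^6b(t)\}/\tau$. This removes the singular surface, but leaves one point $\C^3/\tau$ for each zero of $b$. That singularity is terminal, so it has no crepant resolution. However, if we replace $z_2$ by $\bar z_2$ then $\tau$ becomes scalar multiplication by $\varpi$, and the point can be resolved by Calabi's Ricci-flat metric on $\mathcal O_{\CP^2}(-3)$. Every zero of $b$ therefore contributes a class to $H^2$.

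It remains to find metrics whose Ricci curvature does not grow with the number of zeros. Near a zero we use a complete Calabi-Yau metric on $\C^3$. Between the zeros $b$ has to pass from holomorphic to antiholomorphic behaviour, and the semiflat metric has a large Ricci tensor which does not improve as $\eps\to0$. We cancel it by explicit corrections along the fibres. These corrections grow quadratically away from $\Sigma$, which is just slow enough for a logarithmic cutoff to remove them.

The guiding idea is due to Y. Li \cite{Li}, who constructed a Calabi-Yau metric on $\C^3$ from the semiflat metric of the quadric fibration, by inverting the Laplacian fibrewise on the slowly decaying errors. Related metrics were found independently by Conlon and Rochon \cite{CR} and by Sz\'ekelyhidi \cite{Sz}, and a general existence theorem has recently been given by J. Liu \cite{Liu}. In particular, the existence of a Calabi-Yau metric adapted to our $f$ is contained in \cite{Sz}. We redo it by Li's method because we need invariance and a specific error estimate. The new steps are the non-K\"ahler version of the fibrewise correction in Section \ref{nonkahler}, and its use to produce many resolvable orbifold points.

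Several other ingredients have precedents. I know the examples of Hein and Naber, which concern $A_k$-type singularities, only through the accounts in \cite{CN,Li}. The quotient ALE spaces were studied by \c{S}uvaina \cite{Suvaina}. Families of ALE spaces are glued along a singular stratum in \cite{JK}, and ALE spaces with incompatible orientations are combined in \cite{BK}. The role of the curvature at an orbifold point in desingularisation problems was discovered by Biquard \cite{Biquard}; see also \cite{MV,Ozuch}.

\section{The Gibbons-Hawking metric}

We begin with the fibres of $f$. Our conventions are $dd^c=\frac{i}{2}\partial\bar\partial$ and $H(u)=\sum u_{j\bar k}\,dz_j\,d\bar z_k$, where products of $1$-forms are symmetric. Thus $H(|z|^2)$ is the Euclidean metric, and a K\"ahler metric satisfies $\Tr_\omega dd^cu=\frac14\Delta u$ and $\Ric=-2H(\log\det g_{j\bar k})$. We measure $\Ric$ in the operator norm.

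Let $V_w=\{f=w\}$, and let $\C^*$ act by $\lambda\cdot p=(\lambda^3z_1,\lambda^3z_2,\lambda^2z_3)$, so that $f$ has weight $6$. The map $v\mapsto(v_1^3,v_2^3,v_1v_2)$ identifies $\C^2/\Z_3$ with $V_0$, and
\[
V_0/\tau=\C^2/\Gamma,\qquad \Gamma=\langle \mathrm{diag}(e^{2\pi i/9},e^{4\pi i/9})\rangle .
\]
The fibres carry the holomorphic volume forms $\Omega_w=dz_1\wedge dz_3/z_1$, which satisfy $df\wedge\Omega_w=-dz_1\wedge dz_2\wedge dz_3$.

\subsection{The K\"ahler potential}

On $V_w$ we have $z_1z_2=\prod_{j=1}^3(z_3-\varpi^j\zeta)$, where $\zeta^3=-w$. Put $d_j=(|z_3-\varpi^j\zeta|^2+s^2)^{1/2}$, and determine $s\in\R$ by
\begin{equation}\label{height}
|z_1|^2-|z_2|^2=\prod(d_j+s)-\prod(d_j-s).
\end{equation}
The right side is an increasing bijection of $\R$ as a function of $s$. The two products multiply to $|z_1z_2|^2$, so they equal $|z_1|^2$ and $|z_2|^2$ respectively. Define
\[
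\rho=\tfrac23(d_1+d_2+d_3),\qquad r=\sqrt\rho .
\]
Then $\rho$ is continuous on $\C^3$, positive away from $0$, $\tau$-invariant, and $\rho(\lambda\cdot p)=|\lambda|^2\rho(p)$. In particular $|w|\leq Cr^6$. On $V_0$ we have $\rho=|v|^2$.

\begin{lem}\label{GH}
The function $\rho$ is smooth on $\{f\neq0\}$. The restriction $g_V$ of $H(\rho)$ to a fibre is a K\"ahler metric, whose determinant in holomorphic coordinates $y_1,y_2$ is $m=\frac19|\Omega_w/(dy_1\wedge dy_2)|^2$.
\end{lem}

\begin{proof}
Where all $d_j>0$, the right side of (\ref{height}) is smooth with positive $s$-derivative, so $s$ is smooth. If $d_j=0$ at a point with $w\ne0$, then $z_1=z_2=0$ there and the other $d_i$ are positive. The identities
\[
d_j+s=|z_1|^2\Big/\prod_{i\neq j}(d_i+s),\qquad d_j-s=|z_2|^2\Big/\prod_{i\neq j}(d_i-s)
\]
and the implicit function theorem show that $s$ and $d_j$ are smooth nearby.

Where $z_1\neq0$, regard $K=\sum d_j$ as a function of $z_3$ and $L=\log|z_1|^2=\sum\log(d_j+s)$. Then $K_L=s$ and $K_{LL}=(\sum d_j^{-1})^{-1}$. The Legendre transform $K-sL=\sum(d_j-s\log(d_j+s))$, as a function of $(s,z_3)$, gives
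\[
K_{3\bar3}-|K_{L3}|^2/K_{LL}=(K-sL)_{3\bar3}=\tfrac14\sum d_j^{-1}.
\]
So in the coordinates $(\log z_1,z_3)$ the complex Hessian of $\rho$ is positive with determinant $\frac19$. The claim extends over $z_1=0$ by continuity.
\end{proof}

For $w\neq0$ this is the Gibbons-Hawking ALE metric \cite{GH} with three centres at the vertices of an equilateral triangle. We write $\nabla_V,\Delta_V$ for the fibrewise operators. Note that $\Delta_V\rho=8$.

\subsection{Dependence on the fibre}

The function $f$ is a submersion along the compact set $\{r=1\}$. Cover this set by finitely many holomorphic charts $(w,y)$ with $w=f$ and $y\in\C^2$, and dilate them, giving $y$ weight $1$. Each $p\neq0$ is then the centre of a polydisc with $w$-radius $cr(p)^6$ and $y$-radius $cr(p)$. We call these the \emph{standard charts}. For a weight function $W$, we write $u=O^*(W)$ if in the standard charts
\[
|\partial_y^i\partial_w^ju|\leq C_{ij}\,W\,r^{-i}|w|^{-j}\qquad\text{for all }i,j\geq 0,
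\]
where the derivatives may be holomorphic or antiholomorphic.

Choose a smooth, positive, $\tau$-invariant function $\rho_0$ on $\C^3\setminus0$, with the same homogeneity as $\rho$, which equals $\rho$ on $V_0$.

\begin{lem}\label{expansion}
We have $|\partial_y^i\partial_w^j\rho_0|\leq C_{ij}r^{2-i-6j}$, and
\[
\rho-\rho_0=O^*(|w|^{2/3}r^{-2}),\qquad |\nabla_V\rho|^2-4\rho=O^*(|w|^{2/3}r^{-2}).
\]
\end{lem}

\begin{proof}
By homogeneity we may take $r=1$, and only small $w$ needs discussion. There (\ref{height}) shows that both differences are smooth functions of $(y,\zeta)$. They vanish at $\zeta=0$ and are invariant under $\zeta\mapsto\varpi\zeta$, so they vanish to second order. Now use $\partial_w=-\frac13\zeta^{-2}\partial_\zeta$.
\end{proof}

Hence $\rho_{y\bar y}=O^*(1)$ is uniformly positive definite, and $\rho_{w\bar y}=O^*(|w|^{-1/3}r^{-3})$. Call a vector horizontal if it is $H(\rho)$-orthogonal to the fibre, and extend fibrewise tensors by zero on horizontal vectors. Then
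\begin{equation}\label{gamma}
H(\rho)=g_V+\gamma|dw|^2,\qquad \gamma=O^*(|w|^{-4/3}r^{-2}),
\end{equation}
where $\gamma$ is the Schur complement of $\rho_{y\bar y}$.

Let $E$ be the real vector field generating the dilations. Its $(1,0)$ part is holomorphic and satisfies $E^{1,0}\rho=\rho$, so
\begin{equation}\label{euler}
H(\rho)(E,\cdot)=\tfrac12d\rho .
\end{equation}
The vertical part of $E$ is therefore $\frac12\nabla_V\rho$. Since $\mathcal L_Eg_V=2g_V$, the horizontal part $E^h$ satisfies
\begin{equation}\label{variation}
\mathcal L_{E^h}g_V=2g_V-\nabla_V^2\rho\qquad\text{on vertical vectors.}
\end{equation}

\subsection{Inverting the Laplacian on the fibres}

\begin{lem}\label{poisson}
There are smooth $\tau$-invariant functions $u_1,u_2$ on $\{f\neq0\}$ with
\[
\Delta_Vu_1=-4\gamma,\quad u_1=O^*\big(|w|^{-4/3}(r|w|^{-1/6})^{1/5}\big),\qquad
\Delta_Vu_2=4\rho,\quad u_2=O^*(r^4).
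\]
\end{lem}

\begin{proof}
On an ALE $4$-manifold the Laplacian maps the weighted space of growth $r^{1/5}$ onto that of growth $r^{-9/5}$, with estimates for all derivatives (see \cite{Bartnik}). On $V_1$ we apply this to $-4\gamma$, and to
\[
4\rho-\Delta_V(\rho^2/6)=\tfrac13(4\rho-|\nabla_V\rho|^2),
\]
both of which are $O(r^{-2})$. This gives $u_1$ and $u_2-\rho^2/6$ on $V_1$. Average over $\tau$ and the sixth roots of unity in $\C^*$, and extend by $u_1(\lambda\cdot p)=|\lambda|^{-8}u_1(p)$ and $u_2(\lambda\cdot p)=|\lambda|^4u_2(p)$. In a standard chart $E^{1,0}=6w\partial_w+O^*(r)\partial_y$, so homogeneity converts the bounds for $y$-derivatives into bounds for $w$-derivatives.
\end{proof}

\section{The model metric on $\C^3$}

\subsection{The ansatz and its error}

Put $a=|w|+r$, and note that $r\geq ca^{1/6}$ for large $a$. Let $\chi_0$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. For large $a$ define
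\begin{equation}\label{ansatz}
\Psi=|w|^2+\rho_0+\chi_0(\rho_0/|w|^2)\,(\rho-\rho_0+u_1).
\end{equation}
In this section $\partial$ denotes any coordinate derivative in a standard chart.

\begin{lem}\label{error}
For large $a$ the tensor $H(\Psi)$ is uniformly equivalent to the Euclidean metric of the standard charts, with $|\partial^kH(\Psi)|\leq C_kr^{-k}$. The function $F=\log(m/\det\Psi_{j\bar k})$ satisfies $|\partial^kF|\leq C_ka^{-3}r^{-k}$. Moreover $|\nabla\Psi|^2=(4+o(1))\Psi$ as $a\to\infty$.
\end{lem}

\begin{proof}
On the support of the cutoff, $r\leq C|w|$, so $a$ is comparable to $|w|$ and $u_1=O^*(a^{-7/6})$.

If $\rho_0\leq|w|^2$, then $\Psi=|w|^2+\rho+u_1$. From $r\geq ca^{1/6}$ we get
\[
\begin{gathered}
\rho_{w\bar y}=O^*(a^{-5/6}),\qquad \gamma=O^*(a^{-5/3}),\\
(u_1)_{y\bar y}=O^*(a^{-3/2}),\qquad (u_1)_{w\bar y}=O^*(a^{-7/3}),\qquad (u_1)_{w\bar w}=O^*(a^{-19/6}).
\end{gathered}
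\]
The determinant is the product of the fibre determinant and its Schur complement, so
\[
\det\Psi_{j\bar k}=m\big(1+\tfrac14\Delta_Vu_1+O^*(a^{-3})\big)\big(1+\gamma+O^*(a^{-3})\big)=m\big(1+O^*(a^{-3})\big).
\]

If $\rho_0\geq|w|^2$, then $r$ is comparable to $a$. The last term of (\ref{ansatz}) contributes $O(a^{-19/6})$ to the metric. Replacing $\rho_0(w,y)$ and $m(w,y)$ by their values at $w=0$ changes the metric and $m$ by $O(a^{-5})$. Each derivative of these errors gains a factor $a^{-1}$. Finally, the complex Hessian of $|w|^2+\rho_0(0,y)$ has determinant exactly $m(0,y)$.

In both regions $H(\Psi)$ differs by $o(1)$ from the block diagonal metric with blocks $1$ and $\rho_{y\bar y}$. Also $\Psi_w=\bar w+o(1)$ and $\Psi_y=\rho_y+o(1)$. The gradient estimate now follows from Lemma \ref{expansion}.
\end{proof}

We modify $\Psi$ on a compact set to make it smooth, $\tau$-invariant and strictly plurisubharmonic on $\C^3$. To do so, compose it with a convex function which is constant for small arguments and is the identity for large ones, and add a small multiple of $\sum|z_i|^2$ cut off far away. Then $\omega=dd^c\Psi$ is complete with bounded geometry. Since $m$ is the density of a constant multiple of Lebesgue measure, $F$ is smooth on $\C^3$.

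\subsection{Perturbation into a Calabi-Yau metric}

We use the following result of Cheng and Yau \cite{CY}, in the form employed in \cite{TY,Hein}. Suppose a complete K\"ahler manifold has holomorphic charts of uniform size about all points, in which $\omega$ is uniformly equivalent to the Euclidean metric and $\omega,F$ are bounded with all derivatives. Then for $0<\delta\leq1$ the equation
\begin{equation}\label{CYeq}
(\omega+dd^c\psi_\delta)^3=e^{F+\delta\psi_\delta}\omega^3
\end{equation}
has a unique solution which is bounded with all derivatives and has $\omega+dd^c\psi_\delta$ uniformly equivalent to $\omega$. If $\sup|\psi_\delta|$ is bounded independently of $\delta$, then all these bounds are independent of $\delta$.

\begin{prop}\label{model}
There is a $\tau$-invariant complete Ricci-flat K\"ahler metric $g_*=H(\Psi+\psi)$ on $\C^3$, with
\[
|\partial^k\psi|\leq C_k\,a^{-1}r^{-k}\qquad\text{for large }a .
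\]
It satisfies $g_*\geq|dw|^2$.
\end{prop}

\begin{proof}
Let $\Theta=\Psi+\text{const}$. By Lemma \ref{error}, for a large constant we have $\Theta\geq1$ and $Q:=\frac14|\nabla\Theta|^2\leq\frac32\Theta$ everywhere. For any function $h$, the eigenvalues of $dd^ch(\Theta)$ relative to $\omega$ are $h',h',h'+Qh''$. Put $\xi=\Lambda\Theta^{-3/2}$, with $\Lambda$ so large that $e^{-3\xi/4}\leq e^F\leq1+\xi/4$. Define $h_\pm$ by
\[
h_+'=1-\xi,\qquad (h_-')^3=1+\xi,\qquad h_\pm-\Theta\to0\ \text{ as }\Theta\to\infty .
\]
Then $h_-<\Theta<h_+$ and $|h_\pm-\Theta|\leq2\Lambda\Theta^{-1/2}$. The form $dd^ch_-$ is positive, with volume ratio $1+\xi-Q\xi/(2\Theta)\geq e^F$. At any point where $dd^ch_+$ is positive, we have $\xi<1$, and its volume ratio is at most $(1-\xi)^2(1+5\xi/4)\leq e^F$.

We claim that $h_-\leq\Theta+\psi_\delta\leq h_+$. At a positive maximum of $\Theta+\psi_\delta-h_+$ we would have $0<\omega+dd^c\psi_\delta\leq dd^ch_+$. Then (\ref{CYeq}) gives $\psi_\delta\leq0$ there, which is absurd. If a positive supremum is not attained, the Omori-Yau maximum principle gives the same contradiction along a divergent sequence, because $F$ and $dd^c(h_+-\Theta)$ tend to zero. The lower bound is proved in the same way.

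A subsequence of $\psi_\delta$ thus converges to a solution $\psi=O(a^{-1})$ of (\ref{CYeq}) with $\delta=0$. It is invariant by the uniqueness of $\psi_\delta$, and $g_*$ is Ricci-flat and uniformly equivalent to $H(\Psi)$.

Rescale a coordinate ball of radius $cr$ to unit size. The interior estimates of Calabi and Evans-Krylov bound all derivatives of $g_*$ there. Hence $r^{-2}\psi$ solves a uniformly elliptic linear equation with uniformly smooth coefficients and right side $e^F-1$. Schauder estimates bound its derivatives by $C(a^{-1}r^{-2}+a^{-3})\leq Ca^{-1}r^{-2}$, which is the stated decay.

For the last claim we argue as in \cite{Li}. The function $\Tr_{\omega_*}dd^c|w|^2$ is subharmonic by the Bochner formula and tends to $1$ at infinity, so it is at most $1$.
\end{proof}

\section{A non-K\"ahler ansatz}\label{nonkahler}

\begin{Def}
Let $\Sigma$ be a compact Riemann surface with a conformal metric $g_\Sigma$, and let $\Phi$ be a nonconstant meromorphic function with simple zeros and poles. We call $(\Sigma,g_\Sigma,\Phi)$ \emph{admissible} if $g_\Sigma$ is a constant multiple of $|d\Phi|^2$ near each zero, and of $|d(1/\Phi)|^2$ near each pole. We write $S$ for the set of zeros and poles.
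\end{Def}

Fix such data. Let $\varphi$ be a smooth function of $|\Phi|$, with $\varphi=0$ for $|\Phi|\leq\frac12$ and $e^{6\varphi}=|\Phi|^{-2}$ for $|\Phi|\geq2$. Then
\[
b=e^{6\varphi}\Phi
\]
equals $\Phi$ near the zeros and $1/\bar\Phi$ near the poles. It is smooth on $\Sigma$, vanishes exactly on $S$, and near each point of $S$ it is a local coordinate with $g_\Sigma=\kappa^2|db|^2$ for some constant $\kappa>0$. So
\[
Z_\eps=\{(p,t)\in\C^3\times\Sigma:\ f(p)=\eps^6b(t)\}
\]
is a smooth $6$-manifold, on which $\tau$ acts with fixed set $\{0\}\times S$. Let $R=r(p)$. Over $\Sigma\setminus S$ we have the semiflat tensor
\[
g_{sf}=g_\Sigma+p^*H(\rho).
\]

Fix a compact set $\Sigma^\circ\subset\Sigma\setminus S$. Constants in this section may depend on all these choices, but not on $\eps$. Over $\Sigma\setminus S$ the substitution $p=\eps e^{\varphi(t)}\cdot p'$ identifies $Z_\eps$ with the fixed complex manifold
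\[
\mathcal X=\{(p',t): f(p')=\Phi(t)\}.
\]
On $\mathcal X$ the symbols $\rho,\gamma,u_i,g_V$ and the horizontal spaces are pulled back by $p'$. Thus $R^2=\eps^2e^{2\varphi}\rho$, and $R\geq c\eps$ over a neighbourhood of $\Sigma^\circ$. We use holomorphic coordinates $(t,x)$, where $x=\eps y$ and $(w,y)$ is a standard chart at $p'$. A tensor is $\Os(R^l)$ if its components satisfy
\[
|\partial_x^i\partial_t^j(\cdot)|\leq C_{ij}R^{l-i}\qquad\text{for all }i,j\geq0 .
\]
For instance, $\eps^2\rho$ and $\eps^2\gamma$ are $\Os(R^2)$, and $\eps^4u_i=\Os(R^4)$. The $xx$, $xt$ and $tt$ components of $\eps^2g_V$ are $\Os(1)$, $\Os(R)$ and $\Os(R^2)$. The horizontal lift of $\partial_t$ is $\partial_t+\Os(R)\partial_x$.

\begin{prop}\label{adiabatic}
There is $R_0>0$ such that for all small $\eps$ the region $\{t\in\Sigma^\circ,\ R<R_0\}\subset Z_\eps$ carries a $\tau$-invariant metric $g_{ad}$ with
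\[
g_{ad}=g_{sf}+\Os(R^2),\qquad |\Ric(g_{ad})|\leq CR .
\]
\end{prop}

The proof occupies the rest of this section. We work over a slightly larger compact set than $\Sigma^\circ$, with $R$ small.

\subsection{The Ricci curvature of a conformally K\"ahler metric}

Let $g_B=e^{-2\varphi}g_\Sigma$, with Gauss curvature $K_B$, and write $|d\Phi|^2=q\,g_B$. For a real function $\alpha(t)$ to be chosen later, consider the K\"ahler metric on $\mathcal X$
\[
g_K=g_B+\eps^2H(\rho)+\eps^4H(u),\qquad u=qu_1-\tfrac12\alpha u_2 .
\]
By (\ref{gamma}), $g_K=g_B+\eps^2g_V+\Os(R^2)$. Expanding the determinant as in Lemma \ref{error},
\[
\begin{split}
\log\det g_K&=\log\det g_B+\log m+\eps^2(q\gamma+\tfrac14\Delta_Vu)+\Os(R^4)\\
&=\log\det g_B+\log m-\tfrac12\alpha\eps^2\rho+\Os(R^4).
\end{split}
\]
The function $\log m$ is pluriharmonic, so
\begin{equation}\label{ricK}
\Ric(g_K)=K_Bg_B+\alpha\eps^2g_V+\Os(R).
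\end{equation}

Next we compute the Hessian $\nabla^2\varphi=\frac12\mathcal L_{\nabla\varphi}g_K$. Let $X$ be the horizontal lift of $\nabla_B\varphi$. Then $\nabla\varphi=X+\Os(R^2)$, so
\[
\nabla^2\varphi=\nabla_B^2\varphi+\tfrac12\mathcal L_X(\eps^2g_V)+\Os(R).
\]
The $xt$ and $tt$ components of the middle term are $\Os(R)$. Because $\varphi$ is a function of $|\Phi|$ and $\Phi$ is holomorphic, $\nabla_B\varphi$ annihilates $\arg\Phi$. That is,
\[
d\Phi(\nabla_B\varphi)=6\mu\Phi\qquad\text{for a \emph{real} function }\mu(t).
\]
Hence $X$ projects to $\mu E^h$ in $\C^3$, and (\ref{variation}) gives
\begin{equation}\label{hess}
\nabla^2\varphi=\nabla_B^2\varphi+\mu\eps^2\big(g_V-\tfrac12\nabla_V^2\rho\big)+\Os(R).
\end{equation}
The middle term is trace-free, since $\Delta_V\rho=8$.

Now set $\hat g=e^{2\varphi}g_K$. In real dimension $6$,
\[
\Ric(\hat g)=\Ric(g_K)-4(\nabla^2\varphi-d\varphi^2)-(\Delta\varphi+4|\nabla\varphi|^2)g_K .
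\]
Define a function and a symmetric tensor on the base by
\[
T=\Delta_B\varphi+4|d\varphi|_B^2,\qquad A=(K_B-T)g_B-4\nabla_B^2\varphi+4d\varphi^2 .
\]
Neither depends on $\alpha$. From (\ref{ricK}) and (\ref{hess}),
\begin{equation}\label{richat}
\Ric(\hat g)=A+(\alpha-4\mu-T)\,\eps^2g_V+2\mu\,\eps^2\nabla_V^2\rho+\Os(R).
\end{equation}

\subsection{Cancelling the error terms}

Let $\hat g_V=\eps^2e^{2\varphi}g_V$. For a function $\beta(t)$, put
\[
P=R^2\big(\tfrac14A+\beta\hat g_V\big)=\Os(R^2).
\]
To leading order the effect of $P$ on the Ricci tensor can be computed one fibre at a time. Indeed, take a point over $t_0$ and rescale a coordinate ball of radius $cR$ about it to unit size. There $\hat g$ differs by $O(R)$ in $C^2$ from the product of the flat plane $(T_{t_0}\Sigma,g_\Sigma)$ with the fibre metric $\hat g_V$ at $t_0$. The perturbation $P$ has size $O(R^2)$, and differs by $O(R^3)$ from the $t$-independent tensor given by the same formula on this product. The Ricci tensor is a smooth function of the $2$-jet of the metric. So, after scaling back,
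\[
\Ric(\hat g+P)=\Ric(\hat g)+\Ric'(P)+O(R),
\]
where $\Ric'$ is the linearisation on the product:
\[
2\Ric'(P)_{ij}=-\nabla^k\nabla_kP_{ij}+\nabla^k\nabla_iP_{jk}+\nabla^k\nabla_jP_{ik}-\nabla_i\nabla_j\Tr P .
\]
On the product, $A$ and $\hat g_V$ are parallel, and $R^2$ is a function on the fibre with Laplacian $8$. Therefore
\[
\Ric'(P)=-A-4\beta e^{2\varphi}\,\eps^2g_V-\big(\beta+\tfrac18\Tr_{g_\Sigma}A\big)e^{2\varphi}\,\eps^2\nabla_V^2\rho .
\]
These are the same three types of terms as in (\ref{richat}). All of them cancel if we take
\[
\beta=2\mu e^{-2\varphi}-\tfrac18\Tr_{g_\Sigma}A,\qquad \alpha=4\mu+T+4\beta e^{2\varphi},
\]
and then $|\Ric(\hat g+P)|\leq CR$.

\begin{rmk}
Eliminating $\beta$ gives $e^{-2\varphi}\alpha=\frac32\,b^{-1/3}\Delta_\Sigma(b^{1/3})-K_\Sigma$. Thus over a flat base, $\alpha$ measures the failure of the Gibbons-Hawking centres to move harmonically.
\end{rmk}

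\subsection{Comparison with the semiflat metric}

Pulling back $H(\rho)$ by $p=\eps e^\varphi\cdot p'$ and using (\ref{euler}), we find
\[
g_{sf}=g_\Sigma+\eps^2e^{2\varphi}\big(H(\rho)+d\varphi\,d\rho+\rho\,d\varphi^2\big)
=\hat g+d\varphi\,d(R^2)+\Os(R^2).
\]
The term $d\varphi\,d(R^2)$ is only $\Os(R)$, but it is produced by a diffeomorphism. Let $G$ be the time one flow of $\frac12R^2$ times the horizontal lift of $\nabla_{\Sigma}\varphi$. It commutes with $\tau$, and in coordinates
\[
G(t,x)=\big(t+\tfrac12R^2\nabla_\Sigma\varphi+\Os(R^4),\ x+\Os(R^3)\big).
\]
For small $R_0$ it is an embedding of $\{t\in\Sigma^\circ, R<R_0\}$ into our region, and $R\circ G$ is comparable to $R$. Pulling back by $G$ adds $d\varphi\,d(R^2)+\Os(R^2)$ to $g_\Sigma$, and changes the rest of $\hat g+P$ by $\Os(R^2)$. So $g_{ad}=G^*(\hat g+P)$ satisfies Proposition \ref{adiabatic}. \qed

\section{Gluing}

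\subsection{Interpolating between metrics}

\begin{lem}\label{interpolate}
Let $g,g'$ be metrics on an open subset of $\R^n$ with eigenvalues in $[\Lambda^{-1},\Lambda]$, and let $0\leq\chi\leq1$. Suppose that at some point, for a number $R>0$ and $j=1,2$,
\[
|\partial^jg|\leq\Lambda R^{-j},\quad |g'-g|\leq\nu,\quad |\partial^j(g'-g)|\leq\nu R^{-j},\quad |\partial^j\chi|\leq\theta R^{-j},
\]
where $\nu,\theta\leq\Lambda$. Then at that point $g_\chi=\chi g'+(1-\chi)g$ satisfies
\[
|\Ric(g_\chi)-\chi\Ric(g')-(1-\chi)\Ric(g)|\leq C(n,\Lambda)(\theta\nu+\nu^2)R^{-2}.
\]
\end{lem}

\begin{proof}
Rescale so that $R=1$. The $2$-jet of $g_\chi$ is within $C\theta\nu$ of the convex combination of the $2$-jets of $g$ and $g'$. Apply Taylor's theorem to $\Ric$ as a function of the $2$-jet.
\end{proof}

Given $\theta,\delta>0$, there are $\delta'>0$ and a function $\chi$ of the radius $R$, equal to $1$ for $R\leq2\delta'$ and to $0$ for $R\geq\delta/2$, with $|\partial^j\chi|\leq\theta R^{-j}$. One takes a slowly varying function of $\log R$. With this \emph{logarithmic cutoff}, two metrics which differ by $CR^2$ can be joined with Ricci error at most $C'(\theta+\delta^2)$. This is as small as we please, however large $C$ is.

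\begin{cor}\label{points}
Suppose $g$ is Ricci-flat near an isolated orbifold point of type $\R^n/G$, and let $\eta>0$. We can alter $g$ in an arbitrarily small ball, by an arbitrarily small amount in $C^0$, so that it becomes flat near the point and $|\Ric|\leq\eta$ in the ball. If there is a Ricci-flat ALE manifold asymptotic to $\R^n/G$, we can moreover replace a neighbourhood of the point by a truncated copy of it, of arbitrarily small diameter, still with $|\Ric|\leq\eta$.
\end{cor}

\begin{proof}
In normal coordinates $g$ differs from the flat metric by $O(R^2)$, so a logarithmic cutoff proves the first claim. On a fixed annulus in the flat region, the ALE metric scaled down by a small factor converges smoothly to the flat metric. We interpolate there.
\end{proof}

\subsection{Inserting the model metric}

About each point of $S$ fix a small disc on which $b$ is a coordinate and $g_\Sigma=\kappa^2|db|^2$. Let $\Sigma^\circ$ be the complement of the concentric open discs of half the radius. Over one of the discs, $Z_\eps$ projects diffeomorphically to an open subset of $\C^3$. Define $\ell$ by $\ell^5=\eps^6/\kappa$ and write $p=\ell\cdot\tilde p$. Then $\tilde w=f(\tilde p)=\kappa b/\ell$, so in the variable $\tilde p$
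\[
g_{sf}=\ell^2H(|\tilde w|^2+\rho).
\]
This holds whether $b$ is holomorphic or antiholomorphic. We place the metric $\ell^2g_*$ over the disc.

Over the annulus where the disc meets $\Sigma^\circ$, $|\tilde w|$ is comparable to $\ell^{-1}$, and $r(\tilde p)=R/\ell$. After decreasing $R_0$, the cutoff in (\ref{ansatz}) equals $1$ there. Proposition \ref{model} and the bound $u_1=O^*(a^{-7/6})$ give
\[
|\partial^j(\ell^2g_*-g_{sf})|\leq C\ell^3R^{-2-j}\leq CR^{8/5-j},
\]
because $\ell\leq C\eps^{6/5}$ and $\eps\leq CR$. Here we may use either the rescaled standard charts or the charts $(t,x)$, since the transition maps have uniformly bounded derivatives on balls of radius $cR$ scaled to unit size.

Interpolate between $\ell^2g_*$ and $g_{ad}$ over the annulus, by a fixed cutoff function of $t$. Lemma \ref{interpolate} applies with $\nu=CR^{8/5}$ and $\theta=CR$. We obtain a $\tau$-invariant metric $g_\eps$ on $Z_\eps\cap\{R<R_0\}$, which is Ricci-flat near the fixed points, and satisfies
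\begin{equation}\label{riceps}
|\Ric(g_\eps)|\leq CR^{3/5},\qquad g_\eps\geq(1-CR)\,g_\Sigma .
\end{equation}
The second inequality uses $g_*\geq|dw|^2$ over the discs.

\subsection{Removing a singular surface}

Let $B_\delta\subset\C^2/\Gamma$ be the closed flat ball of radius $\delta$, and let $g_0$ be the product metric on $\C^2/\Gamma\times\Sigma$.

\begin{prop}\label{surgery}
Let $(\Sigma,g_\Sigma,\Phi)$ be admissible and $\eta>0$. For every sufficiently small $\delta$ there is a compact Riemannian orbifold $N$, which near its boundary coincides with $(B_\delta\times\Sigma,g_0)$, such that:
\begin{enumerate}
\item $|\Ric|\leq\sup|K_\Sigma|+\eta$;
\item the singular set consists of $|S|$ points of type $\C^3/\tau$, near which the metric is Ricci-flat;
\item every point is within distance $\eta$ of the boundary, and the projection to $\Sigma$ extends to a $(1+\eta)$-Lipschitz map on $N$.
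\end{enumerate}
\end{prop}

\begin{proof}
Take $N=(Z_\eps\cap\{\rho_0(p)\leq\delta^2\})/\tau$. We choose first $\delta$ and $\theta$, then a logarithmic cutoff $\chi$ with inner radius $\delta'$, and finally $\eps$.

The map $(f,\rho_0)$ is a submersion along $V_0\setminus0$. So for small $\eps$ the region $\delta'\leq\sqrt{\rho_0}\leq\delta$ in $Z_\eps$ is identified with the same region in $V_0\times\Sigma$, by a $\tau$-equivariant map which preserves $t$ and $\rho_0$ and tends smoothly to the identity as $\eps\to0$.

On this region $g_{sf}\to g_0$ smoothly over $\Sigma^\circ$, by Lemma \ref{expansion}. Over the discs, $r(\tilde p)$ and $a(\tilde p)$ are comparable to $\ell^{-1}$, with constants depending on $\delta'$. By (\ref{ansatz}) and Proposition \ref{model}, the $k$-th derivatives of $\Psi+\psi-|\tilde w|^2-\rho_0$ are then $O(\ell^{1+k})$. So $\ell^2g_*\to g_0$ smoothly as well. Together with Proposition \ref{adiabatic}, this gives
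\[
|\nabla_{g_0}^j(g_\eps-g_0)|\leq CR^{2-j}+o(1)\qquad(j\leq2)
\]
as $\eps\to0$, where $C$ is independent of $\delta$ and $\delta'$.

Give $N$ the metric $\chi g_\eps+(1-\chi)g_0$, with $\chi$ evaluated at $\sqrt{\rho_0}$. By (\ref{riceps}) and Lemma \ref{interpolate},
\[
|\Ric|\leq\sup|K_\Sigma|+C(\delta^{3/5}+\theta)+o(1).
\]
This proves the first two claims, and the Lipschitz bound follows from (\ref{riceps}). On the fibres the metric is uniformly equivalent to $g_V$, except on sets of diameter $O(\ell)$ about the singular points. Each fibre is a cone or a rescaling of one ALE space, so any point can be joined to the boundary by a path of length at most $C\delta$.
\end{proof}

\section{The closed manifolds}

\subsection{A Ricci-flat orbifold}

\begin{lem}\label{orbifold}
There is a compact Ricci-flat $4$-orbifold $Y$ whose singular set consists of one point of type $\C^2/\Gamma$ and three isolated points with group $\Z_3$.
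\end{lem}

\begin{proof}
We use a singular member of a family of K3 surfaces with a non-symplectic automorphism (compare \cite{AS}). Let $\sigma=\mathrm{diag}(1,1,\varpi,\varpi,\varpi^2)$ act on $\CP^4$, with coordinate points $e_0,\dots,e_4$. For general $c_i$, consider the invariant surface $X$ given by
\[
x_0^2+x_1^2+x_2x_4=0,\qquad c_0x_0^3+c_1x_1^3+c_2x_2^3+c_3x_3^3+c_4x_0x_3x_4=0 .
\]
The quadric is singular only at $e_3\notin X$, and the only base point of the cubics is $e_4$. By Bertini's theorem $X$ is smooth away from $e_4$. Setting $x_4=1$ and eliminating $x_2$, the equation has quadratic part $c_4x_0x_3$ and contains $c_1x_1^3$. So $e_4$ is an $A_2$ singularity. By adjunction $X$ has a holomorphic volume form, which $\sigma$ multiplies by $\det\sigma=\varpi$.

The fixed set of $\sigma$ in $\CP^4$ consists of the lines $e_0e_1$ and $e_2e_3$, and the point $e_4$. The first line misses $X$, and the second meets it in three points. So $Y=X/\sigma$ has three isolated $\Z_3$ points, and one point whose group has order $9$ and acts freely on $\C^2\setminus0$. Such a group is cyclic, with weights $(1,j)$ modulo $9$. Its subgroup of order $3$ defines $A_2$, so $j\in\{2,5,8\}$. We have $j\neq8$ because the volume form is not invariant, and the cases $j=2,5$ differ by exchanging the coordinates. Hence the group is $\Gamma$.

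The orbifold version of Yau's theorem \cite{Yau} gives a Ricci-flat metric in an invariant K\"ahler class on $X$. By uniqueness it descends to $Y$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

It is enough to treat $n=6$, since we can take products with a flat torus. Fix $k$ and put $\eta=1/k$.

Any two free orthogonal actions of $\Z_3$ on a sphere are conjugate in the orthogonal group. Thus $V_1$ is asymptotic to the tangent cone at each $\Z_3$ point of $Y$. By Corollary \ref{points} we can resolve these three points, and make the metric flat near the fourth. This gives an orbifold $Y_k$ with one singular point and $|\Ric|\leq\eta$. It agrees with $Y$ outside four small balls, and we may assume it is within Gromov-Hausdorff distance $\eta$ of $Y$.

Let $\Sigma=\C/\Z[i]$ and $\Phi(t)=\wp(kt)/\wp'(kt)$. For the square lattice $\wp$ has a double zero at $(1+i)/2$. So $\wp/\wp'$ has simple zeros at $0,(1+i)/2$ and simple poles at $1/2,i/2$, and $|S|=4k^2$. The function $\Phi$ is odd about every $t_0\in S$. At a zero, the flat metric $|d\Phi|^2/|\Phi'(t_0)|^2$ therefore differs from $|dt|^2$ by $O(|t-t_0|^2)$, and the same holds for $1/\Phi$ at a pole. Logarithmic cutoffs give a conformal metric $g_\Sigma$, within a factor $1+\eta$ of $|dt|^2$, which is admissible and has $|K_\Sigma|\leq\eta$.

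In $Y_k\times\Sigma$ replace $B_\delta\times\Sigma$ by the orbifold $N$ of Proposition \ref{surgery}, with $\delta\leq\eta$ small. This changes the space by $O(\eta)$ in the Gromov-Hausdorff distance. To see this, note that in both spaces the boundary of the replaced region is $\eta$-dense in that region, and the projection to $\Sigma$ is $(1+\eta)$-Lipschitz. The part of a path between its first and last visits to the region can therefore be replaced by a path in the boundary, at the cost of a factor $1+\eta$ and an additive error $C\delta$.

There remain $4k^2$ points of type $\C^3/\tau$. Conjugating $z_2$ gives an isometry of this cone with $\C^3/\langle\varpi\rangle$, which is the asymptotic cone of Calabi's Ricci-flat ALE metric on $\mathcal O_{\CP^2}(-3)$ \cite{Calabi}. We resolve all these points by Corollary \ref{points}, at a very small scale. The result is a closed manifold $M_k$ with $|\Ric|\leq2\eta$, within distance $O(\eta)$ of $Y\times T^2$. In particular its diameter is bounded. It contains the product of $\Sigma$ with a fixed open subset of $Y$, so its volume is bounded below.

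Finally, $M_k$ contains $4k^2$ disjoint copies $E_i$ of $\CP^2$ with normal bundle $\mathcal O(-3)$. The Thom class of $E_i$ in $H^2(M_k;\R)$ takes the value $-3\delta_{ij}$ on a line in $E_j$. These classes are therefore independent, and $b_2(M_k)\geq4k^2$. \qed

\subsection{Simply connected examples}

\begin{cor}\label{simply}
For suitable $v,D$, the second Betti number is unbounded among simply connected closed $6$-manifolds satisfying (\ref{class}).
\end{cor}

\begin{proof}
Replace $Y_k$ by the suspension $S^4/\Gamma$, with a fixed metric which is flat near its two singular points. Let $\Sigma$ be the sphere compactifying $\C/\pi\Z$, with a fixed conformal metric equal to $|dt|^2$ near the real circle, and take $\Phi=\tan kt$. Its $2k$ zeros and poles are simple and real, and $\Phi$ is odd about each of them. So the metric can be made admissible as before, with bounded curvature. Apply Proposition \ref{surgery} to both singular spheres and resolve the isolated points. After a fixed rescaling we have (\ref{class}), and $b_2\geq4k$.

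The smooth fibres of $Z_\eps\cap\{\rho_0\leq\delta^2\}\to\Sigma$ are Milnor fibres, so they are simply connected. The projection has local sections at the points of $S$, and $\Sigma$ is a sphere. Hence the total space is simply connected. Since $\tau$ has a fixed point, so is the topological space $N$, and by van Kampen's theorem so is its resolution. Our manifold is the union of two such pieces along a connected set.
\end{proof}

\section{Remarks on further questions}

The logarithmic cutoff changes the Weyl curvature along a singular stratum by a large amount, while changing the Ricci curvature very little. It has no counterpart for Einstein metrics, where the curvature at an orbifold point gives an obstruction to desingularisation \cite{Biquard,MV}. We therefore do not expect that our metrics can be perturbed to Einstein metrics.

\begin{Question}
Is $b_2$ bounded among Einstein manifolds satisfying (\ref{class})?
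\end{Question}

Theorem \ref{main} shows that a proof would need more than the smallness of the traceless Ricci tensor in $C^0$.

The dimension restriction comes from the fact that the singular fibre has real codimension two in the family $V_w$. A one-dimensional base would require a different model in place of the metric on $\C^3$.

\begin{Question}
Is $b_2$ bounded among $5$-manifolds satisfying (\ref{class})?
\end{Question}

\end{document}
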